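\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mD}{\mathbb{D}}
\newcommand{\mG}{\mathbb{G}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\nz}{\mathbf{n}}
\newcommand{\kb}{\overline{\kappa}}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corox}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
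\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Green--Griffiths--Lang--Vojta conjecture]{The Green--Griffiths--Lang--Vojta conjecture for commutative algebraic groups with two-dimensional linear part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex commutative algebraic group whose linear part has dimension at most two, for instance any extension of an abelian variety by $\mathbb{G}_a^2$. We prove the strong form of the Green--Griffiths--Lang--Vojta conjecture for every closed subvariety $X$ of $G$, and we show that all entire curves in $X$ lie in its Lang-like exceptional locus. For an arbitrary commutative algebraic group, we prove the conjecture for the closed subvarieties whose general fiber over the abelian quotient has dimension at most one. This includes every affine variety of dimension $n$ whose Albanese dimension is at least $n-1$.
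\end{abstract}

\maketitle

\section{\bf Introduction}
This paper concerns entire curves in commutative algebraic groups that are not semi-abelian.

The conjectures of Green, Griffiths, Lang, and Vojta predict that three properties of a complex variety $X$ are equivalent: $X$ is of log-general type; the non-constant images of algebraic groups are not dense in $X$; the entire curves are not dense in $X$ (Conjecture~\ref{conj}). For closed subvarieties of semi-abelian varieties this is classical. A general commutative algebraic group is an extension
\begin{equation}\label{eq:chevalley}
0\to H\to G\xrightarrow{\ \pi\ } A\to 0
\end{equation}
of an abelian variety $A$ by a product $H$ of copies of $\mG_a$ and $\mG_m$. We call $H$ the linear part of $G$. The numbers of factors $\mG_a$ and $\mG_m$ are its unipotent rank and toric rank. Morrow and Vojta \cite{MV} proved the conjecture for closed subvarieties of $\mG_a\times A$.

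In unipotent rank one, a closed subvariety is either invariant under $\mG_a$ or generically finite over its image in the semi-abelian variety $G/\mG_a$. So value distribution theory in semi-abelian varieties applies to it. This fails in unipotent rank two, where a hypersurface can be a family of affine plane curves over all of $A$. Our aim is to treat such families, over abelian varieties of any dimension.

For a closed subvariety $X\subseteq G$, put $\rd(X)=\dim X-\dim\overline{\pi(X)}$. We call $X$ \emph{fiberwise hyperbolic} if the general fiber of $X\to\overline{\pi(X)}$ is finite, or is a curve with no component whose normalization is $\mG_a$ or $\mG_m$.

\subsection*{Statement of algebraic results}
We begin by identifying the subvarieties that the conjecture predicts to be pseudo-Brody hyperbolic.

\begin{thmx}\label{thmA}
Let $G$ be a commutative algebraic group over $\mC$, and let $X\subseteq G$ be a closed subvariety with $\rd(X)\leq1$. The following are equivalent:
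\begin{enumerate}
\item $X$ is of log-general type,
\item $X$ is pseudo-groupless,
\item $X$ is fiberwise hyperbolic and its stabilizer in $G$ is finite.
\end{enumerate}
\end{thmx}

\subsection*{Statement of complex analytic results}
Our main theorem allows the linear part $\mG_a^2$, and it does not require \eqref{eq:chevalley} to split.

\begin{thmx}\label{thmB}
Let $G$ be a commutative algebraic group over $\mC$ whose linear part has dimension at most $2$, and let $X\subseteq G$ be a closed subvariety. Then $X$ is Brody hyperbolic modulo its Lang-like exceptional locus, and the strong form of the Green--Griffiths--Lang--Vojta conjecture holds for $X$.
\end{thmx}

We deduce it from a statement with no restriction on the group.

\begin{thmx}\label{thmC}
Let $G$ be a commutative algebraic group over $\mC$, and let $X\subseteq G$ be a closed subvariety with $\rd(X)\leq 1$.
\begin{enumerate}
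\item If $X$ is fiberwise hyperbolic and contains a Zariski dense entire curve, then $X$ is a translate of an abelian subvariety of $G$.
\item The strong form of the Green--Griffiths--Lang--Vojta conjecture holds for $X$.
\end{enumerate}
\end{thmx}

\begin{corox}\label{corD}
Let $X$ be an affine variety, and let $p\colon X\to A$ be a morphism to an abelian variety with $\dim\overline{p(X)}\geq\dim X-1$. Then the strong form of the conjecture holds for $X$. If every fiber of $p$ is Brody hyperbolic of dimension at most $1$, then $X$ is Brody hyperbolic.
\end{corox}

\begin{corox}\label{corE}
Let $G$ be a commutative algebraic group over $\mC$. The Zariski closure of every entire curve in $G$ is a translate of an algebraic subgroup if and only if $G$ is semi-abelian or has linear part $\mG_a$.
\end{corox}

We do not prove the conjecture for all commutative algebraic groups; that statement contains the conjecture for all affine varieties. The smallest linear parts left open are $\mG_a^2\times\mG_m$ and $\mG_a^3$; see Remark~\ref{rem:toric}.

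\subsection*{Related results}
The case $G=\mG_a\times A$ of Theorem~\ref{thmB} is the main analytic theorem of \cite{MV}, whose proof rests on work of Yamanoi \cite{Yam04a,Yam15}. Cadorel, Deng, and Yamanoi \cite[Theorem C]{CDY} proved the conjecture for all smooth quasi-projective varieties of maximal quasi-Albanese dimension. By the dichotomy above, their theorem settles unipotent rank one. The case $\rd(X)=0$ of our results, and with it Corollary~\ref{corE}, can also be derived from it. Recent preprints \cite{Surf,SurfSMT} establish the conjecture and a second main theorem for surfaces, including the logarithmic case. We do not use \cite{CDY,Surf,SurfSMT}.

The new case is therefore $\rd(X)=1$ and $\dim X\geq3$. For an example, let $L$ be very ample on an abelian variety $A$ of dimension at least $2$. Let $X\subset\mG_a^2\times A$ be cut out by a general member of $|\cO(e)\boxtimes L|$ on $\mP^2\times A$, where $e\geq3$. Then $X$ is of log-general type. By the Lefschetz theorem its logarithmic irregularity is $\dim X-1$, so the theorems just quoted do not apply.

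The heart of our proof is Theorem~\ref{thm:siegel}, an analogue of Siegel's theorem for a family of hyperbolic curves over $A$. Let $f$ be an entire curve in the family and let $g$ be its projection to $A$. Estimates of the kind proved by Yamanoi for small functions \cite{Yam04b} bound the growth of $f$ with an error $O(T_g)$. For the proximity of $f$ to the boundary, we reduce this to $o(T_g)$ along a sequence of radii. We do so by rescaling and applying Hopf's boundary lemma to a limit of the Weil function.

Several ingredients are borrowed. Passing to limits of subharmonic functions follows Eremenko and Sodin \cite{ES}. Moduli of pointed curves are used for a similar purpose in \cite{Yam04b}. Lemma~\ref{lem:kolchin} is the Bloch--Ochiai argument in the language of Kolchin \cite{Kol}. The auxiliary section in Lemma~\ref{lem:forms}(2) adapts a construction from \cite{Yam04a}, and Lemma~\ref{lem:prox} is a version of the defect estimates in \cite{SY,NWY}.

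\subsection*{Organization}
Section~\ref{sec:conv} fixes conventions. Sections~\ref{sec:groups} and~\ref{sec:hyp} contain preliminaries on algebraic groups and on hyperbolicity. Theorem~\ref{thmA} is proved in Section~\ref{sec:alg}, the analogue of Siegel's theorem in Section~\ref{sec:siegel}, and the remaining results in Section~\ref{sec:main}.

\section{\bf Conventions}\label{sec:conv}

\subsection{Algebraic geometry}
We work over $\mC$. Varieties and subvarieties are integral, quasi-projective, and of positive dimension. The logarithmic Kodaira dimension $\kb(X)$ is that of a resolution of $X$, and $X$ is of log-general type if $\kb(X)=\dim X$. We use the easy addition inequality and the logarithmic Iitaka fibration from \cite[Chapter 11]{Iit}.

\subsection{Group varieties}
Algebraic groups are connected, but their closed subgroups need not be. The letters $G,H,A,\pi$ are as in \eqref{eq:chevalley}.

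\subsection{Entire curves}
An entire curve is a non-constant holomorphic map from $\mC$. We write $\mD(z,r)$ for an open disc and $\langle u\rangle_r$ for the mean of $u$ on $|z|=r$. Integrals over plane sets are taken with respect to Lebesgue measure, and inequalities for the Laplacian $\Delta$ are meant in the sense of distributions. The symbols $m(r,\cdot)$, $T(r,\cdot)$, and $T_f(r)$ have their usual meaning in Nevanlinna theory \cite{Hay}. ``For nearly all $r$'' means for all $r\geq1$ outside a set of finite measure. The letter $C$ denotes a constant that may change from line to line.

\section{\bf Preliminaries on algebraic groups}\label{sec:groups}

\subsection{Subvarieties of relative dimension one}
Let $X\subseteq G$ be a closed subvariety with $\rd(X)=1$. Let $V$ be a sufficiently small dense open subset of $\overline{\pi(X)}$, and let $X^\circ$ be the normalization of $X\cap\pi^{-1}(V)$. Generic smoothness and Stein factorization give
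\begin{equation}\label{eq:family}
X^\circ=\cC\setminus D,\qquad \cC\to V'\to V.
\end{equation}
Here $V$ is smooth, $V'\to V$ is finite \'etale, $\cC\to V'$ is a smooth projective family of connected curves of some genus $\gamma$, and $D\to V'$ is finite \'etale of some degree $\nu$. The fibers of $X^\circ\to V$ are the normalizations of the fibers of $X$. They are affine, so $\nu\geq1$. Thus $X$ is fiberwise hyperbolic exactly when $2\gamma-2+\nu>0$. Otherwise every fiber of $X^\circ\to V'$ is $\mG_a$ or $\mG_m$.

\begin{lemma}\label{lem:quotient}
Let $X\subseteq G$ be fiberwise hyperbolic, and let $B$ be the identity component of its stabilizer. Then $B$ is an abelian variety, and $X/B\subseteq G/B$ is either a point or fiberwise hyperbolic with finite stabilizer.
\end{lemma}

\begin{proof}
The fibers of $X$ are invariant under $B\cap H$, so this group contains neither $\mG_a$ nor $\mG_m$. Hence it is finite, and $B$ is an abelian variety. The linear part of $G/B$ is $H/(B\cap H)$. So the fibers of $X$ are finite \'etale covers of the fibers of $X/B$, and the last assertion follows.
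\end{proof}

\subsection{The closure of an entire curve over its field of derivatives}\label{ss:kolchin}
Let $f=\exp\circ h$ be an entire curve in $G$, where $h=(h_i)\colon\mC\to\Lie G$ is written in a basis $(\xi_i)$ of invariant vector fields. Let $\cM$ be the field of meromorphic functions on $\mC$. Let $\cR\subset\cM$ be the $\mC$-algebra generated by the $h_i^{(j)}$ with $j\geq1$, and let $\cK$ be its fraction field. We regard $f$ as a point of $G(\cM)$ and denote by $Y$ its Zariski closure in $G_\cK$, which is an integral scheme.

Let $\partial_0$ be the derivation on the structure sheaf of $G_\cK$ or $G_\cM$ that differentiates coefficients. Put $\partial=\partial_0+\sum h_i'\xi_i$. Then $(\partial\phi)(f)=\phi(f)'$, so the ideal of $Y$ is stable under $\partial$.

\begin{lemma}\label{lem:kolchin}
The only non-empty closed subscheme of $Y$ whose ideal is stable under $\partial$ is $Y$ itself. Moreover, $Y_\cM=f+B_\cM$ for a closed subgroup $B\subseteq G$.
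\end{lemma}

\begin{proof}
Let $Z$ be such a subscheme, and let $\tau$ be translation by $f$ on $G_\cM$. The chain rule gives $\partial_0(\phi\circ\tau)=(\partial\phi)\circ\tau$, so the ideal of $Z_\cM-f$ is stable under $\partial_0$. For any complex vector space $W$, a $\partial_0$-stable $\cM$-subspace of $\cM\otimes_\mC W$ is defined over the field of constants $\mC$. Hence $Z_\cM-f=B_\cM$ for a non-empty closed subscheme $B\subseteq G$.

For $a\in B(\mC)$ we have $f+a\in Z(\cM)$, and so $Y+a\subseteq Z\subseteq Y$. Since $Y$ is integral, both inclusions are equalities. Thus $Z=Y$, and $B(\mC)=\{a:Y+a=Y\}$ is a group. Finally, $B$ is reduced because $Y$ is geometrically reduced.
\end{proof}

\section{\bf Notions of hyperbolicity}\label{sec:hyp}

\subsection{Exceptional loci}
We use the terminology of \cite[Section 4]{MV}, in the equivalent form given there for closed subvarieties of algebraic groups.

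\begin{definition}
Let $X\subseteq G$ be a closed subvariety.
\begin{enumerate}
\item The \emph{Kawamata locus} $Z(X)$ is the union of the translates of positive-dimensional algebraic subgroups that are contained in $X$.
\item The \emph{Lang-like exceptional locus} $\Exc'(X)$ is the Zariski closure of the union of the images of the non-constant morphisms to $X$ from $\mG_m$ and from abelian varieties. We call $X$ \emph{pseudo-groupless} if $\Exc'(X)\neq X$.
\item $X$ is \emph{Brody hyperbolic modulo} a closed subset $\Xi$ if $\Xi$ contains all entire curves in $X$. It is \emph{pseudo-Brody hyperbolic} if this holds for some $\Xi\neq X$.
\end{enumerate}
\end{definition}

\begin{conjecture}[Green--Griffiths--Lang--Vojta, strong form]\label{conj}
For a variety $X$, the properties of being of log-general type, pseudo-groupless, and pseudo-Brody hyperbolic are equivalent.
\end{conjecture}

We will use two known facts. The set $Z(X)$ is closed \cite[Theorem 1]{Abr}. The image of a morphism from an abelian variety to $G$ is a translate of an abelian subvariety \cite[Section 5.1]{MV}.

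\subsection{The Poincar\'e metric of a punctured domain}\label{ss:poincare}
Let $\Omega\subset\mC$ be a bounded domain, and let $s\not\equiv0$ be holomorphic near $\overline\Omega$, with zero set $\cZ$. Let $\varrho|dz|$ be the Poincar\'e metric of $\Omega\setminus\cZ$, normalized by $\Delta\log\varrho=\varrho^2$. The Schwarz lemma gives
\begin{equation}\label{eq:rho}
\frac{2}{\diam\Omega}\leq\varrho(z)\leq\frac{2}{\dist(z,\partial\Omega\cup\cZ)}.
\end{equation}
So $\log(\varrho|s|)$ is bounded above near each point of $\cZ\cap\Omega$. It therefore extends to a subharmonic function on $\Omega$, and
\begin{equation}\label{eq:laprho}
\Delta\log(\varrho|s|)\geq\varrho^2\quad\text{on }\Omega.
\end{equation}

\begin{lemma}\label{lem:area}
If $\mD(z,2r)\subseteq\Omega$ contains $m$ points of $\cZ$, then $\int_{\mD(z,r)}\varrho^2\leq C(1+m)$ with an absolute constant $C$.
\end{lemma}

\begin{proof}
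Shrinking $\Omega$ increases $\varrho$. So we may assume that $\Omega=\mD(z,2r)=\mD(0,1)$ and that $s$ is a polynomial with $m$ simple zeros. Then $\varrho^2\leq\Delta\log\varrho+2\pi\sum_{a\in\cZ}\delta_a$ by \eqref{eq:laprho}. For $|z|\leq3/4$, \eqref{eq:rho} gives $0\leq\log\varrho\leq 8+\sum_a2/|z-a|$, and the right side has integral $O(1+m)$. Now test against a cutoff function equal to $1$ on $\mD(0,1/2)$ and supported in $\mD(0,3/4)$.
\end{proof}

\subsection{Families of hyperbolic curves}
The next statement collects what we need from the moduli of curves. On a singular variety, a smooth function or metric is locally the restriction of one on an ambient manifold.

\begin{prop}\label{prop:moduli}
Consider a family \eqref{eq:family} with $\nu\geq1$ and $2\gamma-2+\nu>0$. There are a projective variety $M$ with a Fubini--Study form $\omega$, an effective Cartier divisor $E$ on $M$, and a morphism $\mu\colon\cC\to M$ with $\mu^{-1}(E)=D$ as sets, such that the following hold.
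\begin{enumerate}
\item There is a constant $C$ such that, for every holomorphic map $\phi$ from a hyperbolic Riemann surface to $X^\circ$, the form $(\mu\circ\phi)^*\omega$ is at most $C$ times the Poincar\'e area form.
\item For every $\varepsilon>0$, the bundle $\cO_M(E)$ has a smooth metric whose curvature is at most $\varepsilon\omega$ on a neighborhood of $E$.
\end{enumerate}
\end{prop}

\begin{proof}
We use standard facts from \cite[Chapters XI--XIV]{ACG}. The stack $\overline{\mathfrak M}_{\gamma,\nu+1}$ is the universal curve over $\overline{\mathfrak M}_{\gamma,\nu}$. Its $\nu$ tautological sections are disjoint, and their conormal bundles $\psi_i$ are nef. Let $M$ be the quotient of its coarse space by the permutations of the first $\nu$ markings. Let $E$ be a Cartier multiple of the image of the sections. Then $\cO(-E)|_E$ is nef. \'Etale locally on $V'$ we can number the points of $D$, and the resulting classifying maps glue to give $\mu$.

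(1) Passing to the universal cover, we may assume that $\phi$ is defined on a disc. Then $\mu\circ\phi$ lifts to the Teichm\"uller space of type $(\gamma,\nu+1)$. By Royden's theorem, the Kobayashi metric of this space is the Teichm\"uller metric, whose dual norm is the $L^1$ norm of quadratic differentials \cite{Roy,Gar}. So it suffices to show that a constant multiple of the Teichm\"uller metric dominates $\omega$.

Since $M$ is compact, we can check this locally on the base of a Kuranishi family $u$ of stable curves with markings $x_i$. The cotangent sheaf of the base is $u_*(\Omega_u\otimes\omega_u(\sum x_i))$. A local section has at most simple poles at the markings. Near a node $xy=t$ it has the form $(ax+by)(dx/x)^2$ with $a,b$ holomorphic. Its $L^1$ norms on the smooth fibers are therefore locally bounded, which is the required domination.

(2) For $k\geq1$, the bundle $N=\cO_M(1)(-kE)$ is ample on $E$, and hence on the subscheme $3E$. Choose sections generating a power of $N|_{3E}$, and lift them locally to $M$. Near each point of $E$, the lifts define a metric on $N$ with semipositive curvature. The weights of two such metrics differ by a function in the ideal generated by $t^3$ and $\bar t^3$, where $t$ is a local equation of $E$. Patching the weights with a partition of unity thus gives a smooth metric on $N$ with curvature at least $-\omega$ near $E$. The induced metric on $\cO_M(E)$ has curvature at most $2\omega/k$ there.
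\end{proof}

\section{\bf The Kawamata locus and the logarithmic Kodaira dimension}\label{sec:alg}

\subsection{Three lemmas}

\begin{lemma}\label{lem:fail}
Let $X\subseteq G$ be a closed subvariety. Suppose that its stabilizer is infinite, or that $\rd(X)=1$ and $X$ is not fiberwise hyperbolic. Then $\Exc'(X)=X$, and $X$ is neither of log-general type nor pseudo-Brody hyperbolic.
\end{lemma}

\begin{proof}
In the first case $X$ is a torsor over $X/B$ under a positive-dimensional algebraic group $B$. In the second case $X^\circ\to V'$ has fibers $\mG_a$ or $\mG_m$. In both cases a dense subset of $X$ is covered by non-constant images of commutative algebraic groups. This gives the assertions on $\Exc'(X)$ and on entire curves. These groups have $\kb\leq0$, so easy addition gives $\kb(X)<\dim X$.
\end{proof}

\begin{lemma}\label{lem:Xi}
Let $X\subseteq G$ be fiberwise hyperbolic with finite stabilizer. There is a proper closed subset $\Xi\subset X$, containing $Z(X)$ and $\Exc'(X)$, such that every closed subvariety of $X$ not contained in $\Xi$ is fiberwise hyperbolic.
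\end{lemma}

\begin{proof}
Let $V\subseteq\overline{\pi(X)}$ be a dense open set over which all fibers of $X$ have dimension at most one and receive no non-constant morphism from $\mG_m$. Put $\Xi=Z(X)\cup(X\setminus\pi^{-1}(V))$. This set is closed and has the last property in the statement. It contains $\Exc'(X)$, because images of $\mG_m$ lie in fibers of $\pi$ and non-constant images of abelian varieties lie in $Z(X)$.

Suppose that $x+B\subseteq X$ for an algebraic group $B\neq0$, with $\pi(x)\in V$. Then $B\cap H$ is finite, so $B$ is an abelian variety. The abelian subvarieties of $G$ all lie in one of maximal dimension, so there are countably many. For each $B\neq 0$, the set $\{x:x+B\subseteq X\}$ is a proper closed subset of $X$, since the stabilizer is finite. Hence $\Xi\neq X$.
\end{proof}

\begin{lemma}\label{lem:kappa}
If $Y\subseteq G$ is a fiberwise hyperbolic closed subvariety, then $\kb(Y)\geq0$. If equality holds, then $Y$ is a translate of an abelian subvariety.
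\end{lemma}

\begin{proof}
Suppose that $\rd(Y)=1$, and form \eqref{eq:family} for $Y$. A smooth projective model $W$ of $V'$ is generically finite over its image in $A$, so $\kappa(W)\geq0$. Some resolution of $Y$ maps to $W$, with general fiber an irreducible hyperbolic curve. Kawamata's theorem \cite{Kaw78} states that for a dominant morphism of smooth varieties whose general fiber is an irreducible curve, $\kb$ of the source is at least the sum of $\kb$ of the target and $\kb$ of the fiber. Hence $\kb(Y)\geq1$.

Suppose that $\rd(Y)=0$. Let $W$ be a smooth compactification of a resolution of $Y$, with simple normal crossing boundary $D_W$. Then $W$ has maximal Albanese dimension, so $\kb(Y)\geq\kappa(W)\geq0$. Assume $\kb(Y)=0$. Since $\kappa(W)=0$, the Albanese map $a\colon W\to\Alb(W)$ is surjective with connected fibers \cite[Theorem 1]{Kaw81}, and so it is birational.

The effective canonical divisor of $W$ contains every $a$-exceptional divisor. Thus $a^*a_*D_W\leq m(K_W+D_W)$ for large $m$. A non-zero effective divisor on an abelian variety has positive Iitaka dimension, so $a_*D_W=0$. The rational map $\Alb(W)\dashrightarrow Y\subseteq G$ is therefore defined in codimension one. By Weil's extension theorem \cite[Theorem 4.4.1]{BLR} it is a morphism, and its image $Y$ is a translate of an abelian subvariety.
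\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}
By Lemma~\ref{lem:fail}, each of (1) and (2) implies (3). Assume (3). Then (2) holds by Lemma~\ref{lem:Xi}, and $\kb(X)\geq0$ by Lemma~\ref{lem:kappa}. Suppose that $\kb(X)<\dim X$. Take a very general fiber of the logarithmic Iitaka fibration of a suitable resolution of $X$. It maps properly and birationally onto a closed subvariety $Y\not\subseteq\Xi$ with $\kb(Y)=0$. By Lemmas~\ref{lem:Xi} and~\ref{lem:kappa}, $Y\subseteq Z(X)\subseteq\Xi$, a contradiction. \qed

\section{\bf A Siegel-type theorem over abelian varieties}\label{sec:siegel}

\subsection{Statement}
Let $L$ be a very ample line bundle on an abelian variety $A$. Let $s\in H^0(A,L)$ have reduced divisor $\Sigma$, and put $V=A\setminus\Sigma$. Consider a family \eqref{eq:family} over $V$ with $\nu\geq1$ and $2\gamma-2+\nu>0$. Let $\overline X$ be a normal projective variety containing $\cC$ as a dense open subset, chosen so that $\cC\to A$ and the map $\mu$ of Proposition~\ref{prop:moduli} extend to $\overline X$.

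\begin{theorem}\label{thm:siegel}
Let $f\colon\mC\to\overline X$ be a holomorphic map whose projection $g\colon\mC\to A$ is a Zariski dense entire curve with $g(0)\in V$. Assume that $f(z)\in X^\circ$ whenever $g(z)\in V$. Let $y_1,\dots,y_b$ be regular functions on $X^\circ$. Then for every set $\cE$ of finite measure,
\[
\liminf_{r\to\infty,\ r\notin\cE}\ \frac{1}{T_g(r)}\sum_{i=1}^b m(r,y_i\circ f)=0.
\]
\end{theorem}

The proof occupies the rest of this section. The next subsection involves only $g$ and $s$.

\subsection{Theta functions along $g$}\label{ss:theta}
By the Appell--Humbert theorem, there are linear coordinates on $\Lie A$ in which the sections of $L^\ell$ are entire functions $\theta$ with $|\theta(v)|e^{-\ell|v|^2}$ periodic. Write $g=\exp\circ h$, and put
\[
q=|h|^2,\qquad Q(r)=\langle q\rangle_r=T_g(r)+O(1),
\]
where $T_g$ is taken with respect to $L$. By Parseval's formula, $Q$ is a non-constant power series in $r^2$ with non-negative coefficients. So $r^2=O(Q(r))$, and $\log Q(e^t)$ is convex in $t$.

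Let $\cR,\cK,Y,\partial,B$ be the objects of Subsection~\ref{ss:kolchin} for the curve $g$ in $A$. A \emph{form of degree $\ell\geq0$} is an entire function $\sigma=\sum c_i\theta_i(h)$ with $c_i\in\cR$ and $\theta_i\in H^0(A,L^\ell)$. In particular, we regard $s$ as a non-zero form of degree one. Put
\[
\|\sigma\|_k=e^{-\ell q}\max_{0\leq j\leq k}|\sigma^{(j)}|,\qquad\|\sigma\|=\|\sigma\|_0.
\]
We write $P$ for any function of the shape $C(1+\sum_{j=0}^{J}|h^{(j)}|)^C$. Applying Cauchy's estimates to $\theta_i$ on the ball of radius $1/(1+|v|)$ about $v$ gives
\begin{equation}\label{eq:upper}
\|\sigma\|_k\leq P.
\end{equation}

\begin{lemma}\label{lem:forms}
\leavevmode
\begin{enumerate}
\item For every non-zero form $\sigma$, there are $k\geq0$ and a non-zero $c\in\cR$ with $|c|\leq P\|\sigma\|_k$.
\item For every $N\geq1$, there is a non-zero form $\sigma$ of degree at most $C\sqrt N$ with $\|\sigma\|_N\leq P\|s\|_1$. The constant in the degree bound does not depend on $N$.
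\end{enumerate}
\end{lemma}

\begin{proof}
Let $(x_\alpha)$ be a basis of $H^0(A,L)$, and let $Y_\alpha\subseteq Y$ be the affine chart $x_\alpha\neq0$. Given $z\in\mC$, choose $\alpha$ so that $\|x_\alpha\|(z)$ is maximal. This maximum is bounded below by a positive constant. Hence each element of $\cR[(x_\beta/x_\alpha)_\beta]$ is bounded by $P$ at $z$. By \eqref{eq:upper} and the Leibniz rule, each of $\|\sigma\|_k$ and $\max_{j\leq k}|(\sigma/x_\alpha^\ell)^{(j)}|$ is at most $P$ times the other at $z$. So it suffices to find ideal memberships on the charts $Y_\alpha$ and clear denominators.

(1) The ideals $(\partial^j(\sigma/x_\alpha^\ell):j\geq0)$ glue to a non-zero $\partial$-stable ideal sheaf on $Y$. By Lemma~\ref{lem:kolchin} it is the unit ideal.

(2) Let $Z\subseteq Y$ be the closed subscheme defined on $Y_\alpha$ by $s/x_\alpha$ and $\partial(s/x_\alpha)$, and put $p=\dim Y$. We claim that $Z$ is empty or has dimension at most $p-2$.

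By Lemma~\ref{lem:kolchin}, $(\Sigma_\cK\cap Y)_\cM$ is the fiber of $\Sigma\to A/B$ over the image of $g$. Since $g$ is Zariski dense, this is a base change of the generic fiber, so it is reduced. Thus $s/x_\alpha$ generates the ideal of each component of $\Sigma_\cK\cap Y_\alpha$ at its generic point. If $\partial(s/x_\alpha)$ vanished on a component, the ideal of that component would be $\partial$-stable. Lemma~\ref{lem:kolchin} excludes this, and the claim follows.

Let $W_0$ be the image of $\cK\otimes H^0(A,L^\ell)$ in $H^0(Y,L^\ell)$. Then $\dim W_0\geq\ell^p/p!$, while $h^0(Z,L^\ell)=O(\ell^{p-2})$. Let $W_j$ consist of those $\sigma\in W_0$ for which $\partial^i(\sigma/x_\alpha^\ell)$ lies in the ideal of $Z$ for all $i<j$ and all $\alpha$. By the Leibniz rule, $W_j$ is a $\cK$-subspace, and
\[
\sigma\mapsto\bigl(x_\alpha^\ell\,\partial^j(\sigma/x_\alpha^\ell)\bigr)_\alpha
\]
is a well-defined $\cK$-linear map $W_j\to H^0(Z,L^\ell)$ with kernel $W_{j+1}$. Hence $W_{N+1}\neq0$ for some $\ell=O(\sqrt N)$. Clearing denominators, we obtain a non-zero form $\sigma_0$ and a non-zero $c\in\cR$ with $|c|\,\|\sigma_0\|_N\leq P\|s\|_1$. Take $\sigma=c^{N+1}\sigma_0$.
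\end{proof}

We write $S(r)$ for any function satisfying
\[
|S(r)|\leq C\log\Bigl(2+Q(R)+\frac1{R-r}\Bigr)\quad\text{for all }1\leq r<R.
\]
Cauchy's estimates give $\max_{|z|\leq r}\log P=S(r)$. By Borel's growth lemma, $S(r)=O(\log Q(r))$ for nearly all $r$.

\begin{lemma}\label{lem:prox}
For every non-zero form $\sigma$, we have $\bigl\langle\,\bigl|\log\|\sigma\|\bigr|\,\bigr\rangle_r=S(r)$.
\end{lemma}

\begin{proof}
The positive part of $\log\|\sigma\|$ is controlled by \eqref{eq:upper}. For the negative part, Lemma~\ref{lem:forms}(1) gives
\[
-\log\|\sigma\|\leq\log P-\log|c|+\log\max_{j\leq k}|\sigma^{(j)}/\sigma|.
\]
We have $m(r,1/c)\leq T(r,c)+O(1)=S(r)$. Also $T(r,\sigma^{(j)})\leq\ell Q(r)+S(r)$ by \eqref{eq:upper}. Apply the lemma on the logarithmic derivative \cite[Lemma 2.3]{Hay}, with radii $r$ and $(r+R)/2$, to the non-zero functions among $\sigma,\dots,\sigma^{(k-1)}$. This gives $m(r,\sigma^{(j)}/\sigma)=S(r)$.
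\end{proof}

\subsection{The Weil function of the boundary}
Choose a smooth metric on $\cO_M(E)$ in which the canonical section $1_E$ has norm at most one. For a small constant $\kappa>0$, put
\[
\lambda=-\kappa\log\|1_E\|\circ\mu\circ f\geq0.
\]
Let $\Omega$ be a bounded domain, and let $\varrho$ be attached to $\Omega$ and $s$ as in Subsection~\ref{ss:poincare}. By hypothesis, $f$ maps $\Omega\setminus\cZ$ into $X^\circ$. By the Poincar\'e--Lelong formula and Proposition~\ref{prop:moduli}(1), we can fix $\kappa$, independently of $\Omega$, so that $\Delta\lambda\leq\varrho^2$ on $\Omega$. By \eqref{eq:laprho},
\begin{equation}\label{eq:w}
w=\log(\varrho|s|)-\lambda\quad\text{extends to a subharmonic function on }\Omega.
\end{equation}
Using instead the metrics of Proposition~\ref{prop:moduli}(2), we obtain for each $\varepsilon>0$ a function $\lambda_\varepsilon$ and a constant $C_\varepsilon$, both independent of $\Omega$, with
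\begin{equation}\label{eq:lameps}
|\lambda-\lambda_\varepsilon|\leq C_\varepsilon,\qquad
\Delta\lambda_\varepsilon\leq\bigl(\varepsilon+C_\varepsilon\mathbf 1_{\{\lambda\leq C_\varepsilon\}}\bigr)\varrho^2\quad\text{on }\Omega.
\end{equation}
Both statements remain true, with the same constants, if $f$ is precomposed with a non-constant entire function.

\begin{lemma}\label{lem:lamupper}
We have $\langle\lambda\rangle_r\leq Q(r)+S(r)$.
\end{lemma}

\begin{proof}
Take $\Omega=\mD(0,(r+R)/2)$ in \eqref{eq:w}. Since $s(0)\neq0$, \eqref{eq:rho} gives $\langle w\rangle_r\geq w(0)\geq-\log R-C$. Also $\langle\log|s|\rangle_r\leq Q(r)+C$. By Jensen's formula, $s$ has at most $C(1+Q(R))R/(R-r)$ zeros in $\Omega$. The means $\langle|z-a|^{-1/2}\rangle_r$ are bounded uniformly in $a$ and $r\geq1$. So \eqref{eq:rho} bounds $\langle\varrho^{1/2}\rangle_r$ by a polynomial in $Q(R)$ and $1/(R-r)$. It remains to use $\langle\log\varrho\rangle_r\leq2\log\langle\varrho^{1/2}\rangle_r$.
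\end{proof}

Since $\cC\to V$ is proper, $\overline X\setminus X^\circ$ is the union of the preimages of $E$ and $\Sigma$. The polar divisor of each $y_i$ is thus bounded by a multiple of the sum of their pullbacks. Hence
\[
\log^+|y_i\circ f|\leq C\bigl(1+\lambda+\bigl|\log\|s\|\bigr|\bigr).
\]
\emph{From now on we assume that Theorem~\ref{thm:siegel} fails.} By Lemma~\ref{lem:prox}, there are then $\eta>0$ and a set $\cE$ of finite measure such that
\begin{equation}\label{eq:lamlower}
\langle\lambda\rangle_r\geq\eta Q(r)\quad\text{for all }r\geq1\text{ with }r\notin\cE.
\end{equation}

\subsection{Rescaling}
Let $\Omega=\{\zeta=x+iy:-1<x<5/4,\ |y|<1\}$. Choose a smooth function $\chi_1\geq0$, compactly supported in $(-1,5/4)$, with $\chi_1''\geq0$ on $[0,5/4)$ and $\chi_1''\geq1$ on $[1,9/8]$. Choose a smooth function $\chi_2\geq0$, compactly supported in $(-1,1)$, with integral one. Put $\chi(\zeta)=\chi_1(x)\chi_2(y)$. Fix $K>1$ with $\eta K/16\geq2+\int|\chi_1''|$.

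For large $n$, define $t_n$ by $Q(e^{t_n})=K^n$, and put $d_n=t_{n+1}-t_n$. Since $\log Q(e^t)$ is convex, the $d_n$ are non-increasing. So $t_n=O(n)$. Also $\sum d_n=\infty$, because $t_n\to\infty$. Consider the conditions
\[
d_{n+1}\geq d_n/2,\qquad d_n\geq n^{-2},\qquad
\operatorname{meas}\{t\in[t_{n+1},t_{n+2}]:e^t\in\cE\}\leq d_n/16.
\]
For each condition, the sum of $d_n$ over the $n$ that violate it is finite. For the first one this is because a violation gives $d_n\leq2(d_n-d_{n+1})$. Hence infinitely many $n$ satisfy all three conditions, and we keep only those $n$.

For $\vartheta\in[0,2\pi]$, put $z_{n,\vartheta}(\zeta)=\exp(t_n+i\vartheta+d_n\zeta)$. Take $R=\exp(t_n+3d_n/2)\leq e^{t_{n+2}}$ in the definition of $S(r)$. This shows that $S(r)=O(n)$ uniformly for $r=|z_{n,\vartheta}(\zeta)|$ with $\zeta\in\Omega$. For these radii $Q(r)\leq K^{n+2}$. Moreover, $Q(r)\leq K^n$ if $x\leq0$, and $Q(r)\geq K^{n+1}$ if $x\geq1$. Since $\int\chi_2''=0$, Lemma~\ref{lem:lamupper} and \eqref{eq:lamlower} give, for large $n$,
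\begin{align*}
\frac1{2\pi}\int_0^{2\pi}\!\!\int_\Omega(\lambda\circ z_{n,\vartheta})\,\Delta\chi\ d\vartheta
&=\int\langle\lambda\rangle_{\exp(t_n+d_nx)}\,\chi_1''(x)\,dx\\
&\geq\frac{\eta K^{n+1}}{16}-(K^n+O(n))\int|\chi_1''|\ \geq\ K^n.
\end{align*}
On the other hand, by Lemma~\ref{lem:lamupper} the mean over $\vartheta$ of
\[
\Lambda_{n,\vartheta}=K^n+\int_\Omega(q+\lambda)\circ z_{n,\vartheta}
\]
is $O(K^n)$. So there are $\eta_1>0$ and angles $\vartheta_n$ with $\int_\Omega(\lambda\circ z_{n,\vartheta_n})\Delta\chi\geq\eta_1\Lambda_{n,\vartheta_n}$.

We now pull everything back to $\Omega$ by $z_{n,\vartheta_n}$ and drop $n$ from the notation. Thus $q,\lambda,s,\sigma$ denote sequences of functions of $\zeta$, and $\Lambda=\Lambda_{n,\vartheta_n}\to\infty$, with $n=O(\log\Lambda)$. The density $\varrho$ and the function $w$ are attached to $\Omega$ and $s$. Implied constants do not depend on $n$, and estimates are asserted for large $n$. By construction,
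\begin{equation}\label{eq:contra}
\int_\Omega(q+\lambda)\leq\Lambda,\qquad\int_\Omega\lambda\,\Delta\chi\geq\eta_1\Lambda.
\end{equation}
We record three more properties.
\begin{enumerate}
\item[(R1)] We have $P\leq\Lambda^{O(1)}$ on $\Omega$. From now on derivatives are taken with respect to $\zeta$, which changes $\|\sigma\|_k$ by a factor of at most $\Lambda^{O(1)}$. So \eqref{eq:upper} and Lemma~\ref{lem:forms} hold on $\Omega$ with $\Lambda^{O(1)}$ in place of $P$.
\item[(R2)] For every non-zero form $\sigma$, Lemma~\ref{lem:prox} gives
\[
\int_\Omega\bigl|\log\|\sigma\|\bigr|=O\bigl(n(1+1/d_n)\bigr)=O(\log^3\Lambda).
\]
\item[(R3)] The holomorphic maps $h/\sqrt\Lambda$ are bounded in $L^2(\Omega)$. After passing to a subsequence, $q/\Lambda$ converges to a smooth function $q_\infty$, locally uniformly with all derivatives. In particular, on compact sets $\Delta q=O(\Lambda)$, and $q$ varies by $O(1)$ on discs of radius $1/\Lambda$.
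\end{enumerate}

\subsection{Separation of the zeros of $s$}
We show next that the region where $s$ is exponentially close to having a double zero has negligible Poincar\'e area. Write $\nz_\sigma(U)$ for the number of zeros of $\sigma$ in $U$, counted with multiplicity.

\begin{lemma}\label{lem:zeros}
Let $F\subset\Omega$ be compact, and let $\sigma$ be a non-zero form of degree $\ell$. Uniformly for $\zeta\in F$ and $0<r\leq\frac13\dist(F,\partial\Omega)$, we have
\begin{align}
\nz_\sigma(\mD(\zeta,r))&\leq C_F\,\ell\Lambda r^2+O(r^{-2}\log^3\Lambda),\label{eq:count}\\
\log\|\sigma\|(\zeta)&\geq-\sum_{\sigma(a)=0}\log^+\frac r{|\zeta-a|}-O(r^{-2}\log^3\Lambda),\label{eq:lower}
\end{align}
where $C_F$ does not depend on $\sigma$. In particular, $\nz_\sigma(F)\leq C_F\,\ell\Lambda+O(\log^3\Lambda)$ after enlarging $C_F$.
\end{lemma}

\begin{proof}
We have $\Delta\log\|\sigma\|=2\pi\sum_a\delta_a-\ell\Delta q$. Test this against a cutoff function that equals $1$ on $\mD(\zeta,r)$, is supported in $\mD(\zeta,2r)$, and has Laplacian $O(r^{-2})$. With (R2) and (R3), this gives \eqref{eq:count}. By Jensen's formula and the subharmonicity of $q$, the mean of $\log\|\sigma\|$ over $\mD(\zeta,r)$ is at most $\log\|\sigma\|(\zeta)+\sum_a\log^+(r/|\zeta-a|)$. So \eqref{eq:lower} follows from (R2).
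\end{proof}

In the next two proofs, this lemma is applied to a compact neighborhood of $F$.

\begin{prop}\label{prop:sep}
Let $F\subset\Omega$ be compact, let $\delta>0$, and put $F_1=\{\zeta\in F:\|s\|_1\leq e^{-\delta\Lambda}\}$. Then $\int_{F_1}\varrho^2=o(\Lambda)$.
\end{prop}

\begin{proof}
Put $r_0=\exp(-\Lambda^{1/4})$. Let $(\zeta_i)_{i\in I}$ be a maximal $r_0$-separated subset of $F_1$, and put $U_i=\mD(\zeta_i,2r_0)$. The discs $\mD(\zeta_i,r_0)$ cover $F_1$, and no point lies in more than $25$ of the $U_i$. By Lemma~\ref{lem:area}, it suffices to show that $\sum_i(1+\nz_s(U_i))=o(\Lambda)$.

\smallskip\noindent
\textit{Step 1: $\#I=o(\Lambda)$.}
Fix $N$, and let $\sigma$ be the form given by Lemma~\ref{lem:forms}(2). Then $\|\sigma\|_N(\zeta_i)\leq\Lambda^{O(1)}e^{-\delta\Lambda}$. By Taylor's formula, (R1), and (R3),
\[
\log\|\sigma\|\leq-\delta\Lambda+O(\log\Lambda)\quad\text{on the circle }|\zeta-\zeta_i|=e^{-\delta\Lambda/N}.
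\]
Average \eqref{eq:lower} over this circle, with $r=\Lambda^{-1/4}$. Each zero of $\sigma$ in $U_i$ contributes at most $\delta\Lambda/N$ to the sum. Each other zero contributes at most $\log(1/r_0)=\Lambda^{1/4}$, and by \eqref{eq:count} only $O(\Lambda^{1/2}\log^3\Lambda)$ zeros contribute at all. Hence, uniformly in $i$,
\[
\delta\Lambda\leq\nz_\sigma(U_i)\,\frac{\delta\Lambda}N+O(\Lambda^{3/4}\log^3\Lambda).
\]
So $\nz_\sigma(U_i)\geq N$. Summing over $i$ and using the last assertion of Lemma~\ref{lem:zeros}, we get $N\,\#I\leq C\sqrt N\Lambda+o(\Lambda)$ with $C$ independent of $N$. Thus $\limsup\#I/\Lambda\leq C/\sqrt N$ for every $N$.

\smallskip\noindent
\textit{Step 2: $\sum_i\nz_s(U_i)=o(\Lambda)$.}
Let $k$ and $c$ be given by Lemma~\ref{lem:forms}(1) for the form $s$. By Step~1, the indices with $\nz_s(U_i)\leq k$ contribute $o(\Lambda)$.

Suppose that $\nz_s(U_i)>k$. Write $s=\Pi\phi$, where $\phi$ is holomorphic and $\Pi$ is a monic polynomial of degree $k+1$ with all its roots in $U_i$. By the maximum principle, $|\phi|\leq\Lambda^{O(1)}e^{q(\zeta_i)}$ on $\mD(\zeta_i,1/\Lambda)$. Also $\Pi^{(j)}(\zeta_i)=O(r_0)$ for $j\leq k$. Cauchy's estimates now give
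\[
|c(\zeta_i)|\leq\Lambda^{O(1)}\|s\|_k(\zeta_i)\leq\Lambda^{O(1)}\exp(-\Lambda^{1/4}).
\]
Apply \eqref{eq:lower} to $c$, a form of degree zero, with $r=\Lambda^{-1/10}$. The error term is $o(\Lambda^{1/4})$, so $\zeta_i$ lies within $\Lambda^{-1/10}$ of a zero $a$ of $c$. There are $O(\log^3\Lambda)$ such zeros. By \eqref{eq:count}, each disc $\mD(a,2\Lambda^{-1/10})$ contains $O(\Lambda^{4/5})$ zeros of $s$. So these indices contribute $O(\Lambda^{4/5}\log^3\Lambda)$.
\end{proof}

\begin{prop}\label{prop:deep}
Let $F\subset\Omega$ be compact, let $\delta>0$, and put $F_2=\{\zeta\in F\setminus\cZ:\varrho\|s\|\leq e^{-2\delta\Lambda}\}$. Then $\int_{F_2}\varrho^2=o(\Lambda)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:sep}, it suffices to treat $F_2\setminus F_1$. Let $\zeta$ be a point of this set. By \eqref{eq:rho} we have $\|s\|(\zeta)=O(e^{-2\delta\Lambda})$. Since $\zeta\notin F_1$, it follows that
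\begin{equation}\label{eq:sprime}
|s'(\zeta)|e^{-q(\zeta)}>e^{-\delta\Lambda}.
\end{equation}
By (R1), $\log|s|<\Lambda^C$ on $\Omega$ for some $C$. So $s\exp(-\Lambda^C)$ maps $\Omega\setminus\cZ$ to the punctured unit disc. The Schwarz lemma and $q\geq0$ give
\[
|s'|e^{-q}\leq\varrho\|s\|\,\bigl(\Lambda^C-\log\|s\|\bigr).
\]
If $\dist(\zeta,\cZ)\geq\exp(-\Lambda^2)$, then Lemma~\ref{lem:zeros} with a fixed $r$ gives $-\log\|s\|(\zeta)\leq O(\Lambda^3)$. This contradicts \eqref{eq:sprime}. So $\zeta\in\mD(a,\exp(-\Lambda^2))$ for a zero $a$ of $s$.

By \eqref{eq:sprime} and the bound $\|s\|_2\leq\Lambda^{O(1)}$, we have $|s'-s'(\zeta)|\leq|s'(\zeta)|/2$ on $\mD(a,e^{-2\delta\Lambda})$. Hence $a$ is the only zero of $s$ in this disc. Comparison with the Poincar\'e metric of the punctured disc gives
\[
\int_{\mD(a,\exp(-\Lambda^2))}\varrho^2\leq\frac{2\pi}{\Lambda^2-2\delta\Lambda}.
\]
There are $O(\Lambda)$ possible zeros $a$, and the result follows.
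\end{proof}

\subsection{Proof of Theorem~\ref{thm:siegel}}
We show that $\lambda/\Lambda$ has a superharmonic limit.

\smallskip\noindent
\textit{Step 1: the limit.}
Let $F\subset\Omega$ be compact. By \eqref{eq:rho} and Lemma~\ref{lem:zeros}, $\varrho$ is bounded below and $\int_F\varrho=O(\Lambda)$. So $\int_F|\log\varrho|=O(\log\Lambda)$ by concavity. Together with (R2), this shows that $\Lambda^{-1}\log(\varrho\|s\|)\to0$ in $L^1_{\mathrm{loc}}(\Omega)$. Now
\[
w=\log(\varrho\|s\|)+q-\lambda,
\]
so by \eqref{eq:contra} the subharmonic functions $w/\Lambda$ are bounded in $L^1_{\mathrm{loc}}$. A subsequence converges in $L^1_{\mathrm{loc}}$ to a subharmonic function $w_\infty$ \cite[Theorem 4.1.9]{Hor}. Then $\lambda/\Lambda$ converges in $L^1_{\mathrm{loc}}$ to the lower semicontinuous function
\[
u=q_\infty-w_\infty.
\]
At every point, $u$ is the limit of its means over small discs. In particular $u\geq0$ everywhere. Let $\Omega_+$ be the open set $\{u>0\}$.

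\smallskip\noindent
\textit{Step 2: $u$ is superharmonic on $\Omega_+$.}
Let $\psi\geq0$ be a smooth function with compact support $F\subset\Omega_+$. Choose $\delta>0$ with $u\geq4\delta$ on $F$. By Hartogs' lemma \cite[Theorem 4.1.9]{Hor}, $w\leq q-3\delta\Lambda$ at every point of $F$. In other words,
\[
\lambda\geq3\delta\Lambda+\log(\varrho\|s\|)\quad\text{on }F\setminus\cZ.
\]
Fix $\varepsilon>0$. For large $n$, the part of $F\setminus\cZ$ where $\lambda\leq C_\varepsilon$ is then contained in the set $F_2$ of Proposition~\ref{prop:deep}. By \eqref{eq:lameps} and \eqref{eq:laprho},
\[
\int\lambda\,\Delta\psi\leq\varepsilon\int\psi\varrho^2+o(\Lambda)\leq\varepsilon\int\log(\varrho|s|)\,\Delta\psi+o(\Lambda).
\]
Dividing by $\Lambda$ and passing to the limit gives $\int u\,\Delta\psi\leq\varepsilon\int q_\infty\Delta\psi$. Since $\varepsilon$ is arbitrary, $\Delta u\leq0$ on $\Omega_+$.

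\smallskip\noindent
\textit{Step 3: $\Omega_+$ is empty or equal to $\Omega$.}
Suppose not. Then there are an open disc $U\subseteq\Omega_+$ with $\overline U\subset\Omega$ and a point $\zeta_0\in\partial U$ with $u(\zeta_0)=0$. The function $u$ is positive and superharmonic on $U$. Comparing it with a radial harmonic function on an annulus, as in Hopf's lemma, gives $u\geq\eta_2\dist(\,\cdot\,,\partial U)$ on $U$ for some $\eta_2>0$. Since $u\geq0$ elsewhere, there is $\eta_3>0$ such that the mean of $u$ over $\mD(\zeta_0,r)$ is at least $\eta_3r$ for all small $r$.

On the other hand, the mean of $w_\infty$ over this disc is at least $w_\infty(\zeta_0)=q_\infty(\zeta_0)$. The mean of the smooth function $q_\infty$ is $q_\infty(\zeta_0)+O(r^2)$. So the mean of $u$ is $O(r^2)$, a contradiction.

\smallskip
By Steps 2 and 3, $u$ is superharmonic on $\Omega$, so $\int u\,\Delta\chi\leq0$. But \eqref{eq:contra} gives $\int u\,\Delta\chi\geq\eta_1>0$. This contradiction proves the theorem. \qed

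\begin{remark}\label{rem:toric}
Step 3 depends on the smoothness of $q_\infty$, which comes from the base being an abelian variety. Over a torus, the corresponding limit can be $|\operatorname{Re}\zeta|$, and the argument breaks down. This is why our method does not reach the linear part $\mG_a^2\times\mG_m$.
\end{remark}

\section{\bf The strong form of the Green--Griffiths--Lang--Vojta conjecture}\label{sec:main}

\subsection{Proof of Theorem~\ref{thmC}}
We restate the first part.

\begin{theorem}[= Theorem~\ref{thmC}(1)]\label{thm:dense}
A fiberwise hyperbolic closed subvariety $X\subseteq G$ that contains a Zariski dense entire curve $f$ is a translate of an abelian subvariety of $G$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:quotient}, it suffices to reach a contradiction when $X$ has finite stabilizer. Put $g=\pi\circ f$. By the Bloch--Ochiai theorem \cite{Och,Kaw80}, the Zariski closure of $g(\mC)$ is a translate of an abelian subvariety of $A$. After translating $X$ and replacing $G$ by the preimage of that subvariety, we may assume that $g$ is Zariski dense in $A$. If $A=0$, then $f$ lifts to a hyperbolic curve, which is impossible. So $g$ is non-constant.

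Choose a reduced very ample divisor $\Sigma=\operatorname{div}(s)$ on $A$, large enough that $V=A\setminus\Sigma$ has the following properties. The torsor $G\to A$ has a section over $V$. If $\rd(X)=0$, then $X\cap\pi^{-1}(V)$ is finite over $V$. If $\rd(X)=1$, then \eqref{eq:family} holds. After translating the variable, we may assume that $g(0)\in V$. We use the notation $h$ and $Q$ of Subsection~\ref{ss:theta}, and note that $r^2=O(Q(r))$ and $Q(r)=O(T_f(r))$.

Write $f=\exp\circ\tilde h$, and apply Lemma~\ref{lem:kolchin} to $f$. The resulting subgroup $B$ satisfies $f(\mC)+B\subseteq X$. So it stabilizes $X$ and is finite. Hence the pullback by $f$ of every rational function on $X$ is algebraic over the field generated by the coordinates of $\tilde h',\tilde h'',\dots$. By the lemma on the logarithmic derivative, it follows that
\begin{equation}\label{eq:BO}
T_f(r)=O\Bigl(\sum_i m(r,\tilde h_i')+\log r\Bigr)\quad\text{for nearly all }r.
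\end{equation}

The section identifies $\pi^{-1}(V)$ with $V\times H$. Let $y_i$ and $v_j$ be the coordinates on the factors $\mG_a$ and $\mG_m$ of $H$. On $V\times H$, an invariant $1$-form of $G$ is a constant linear combination of the $dy_i$ and $dv_j/v_j$, plus a regular $1$-form on $V$. Thus each coordinate of $\tilde h'$ is a linear combination of the functions $(y_i\circ f)'$, the functions $(v_j\circ f)'/(v_j\circ f)$, and functions $(\phi\circ g)h_k'$ with $\phi\in\cO(V)$. By Lemma~\ref{lem:prox}, the last of these have proximity function $S(r)$. So \eqref{eq:BO} and the lemma on the logarithmic derivative give $T_f(r)=O\bigl(\sum_i m(r,y_i\circ f)+\log T_f(r)\bigr)$ for nearly all $r$. Therefore
\begin{equation}\label{eq:final}
Q(r)=O\Bigl(\sum_i m(r,y_i\circ f)\Bigr)\quad\text{for nearly all }r.
\end{equation}

If $\rd(X)=0$, the restrictions of the $y_i$ to $X$ are integral over $\cO(V)$. Then $m(r,y_i\circ f)=S(r)$ by Lemma~\ref{lem:prox}, contradicting \eqref{eq:final}.

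If $\rd(X)=1$, the Zariski dense curve $f$ lifts to the normalization of $X$ and to the projective model $\overline X$. The lift takes values in $X^\circ$ on $g^{-1}(V)$. So \eqref{eq:final} contradicts Theorem~\ref{thm:siegel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}(2)]
By Theorem~\ref{thmA} and Lemma~\ref{lem:fail}, it remains to show that a fiberwise hyperbolic $X$ with finite stabilizer is pseudo-Brody hyperbolic. Let $\Xi$ be as in Lemma~\ref{lem:Xi}, and let $Y$ be the Zariski closure of an entire curve in $X$. If $Y\not\subseteq\Xi$, then $Y$ is fiberwise hyperbolic. Theorem~\ref{thm:dense} then gives $Y\subseteq Z(X)\subseteq\Xi$, which is absurd.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
Assume that $\dim H\leq2$. A closed subvariety with $\rd=2$ is invariant under $H$. By Lemma~\ref{lem:fail}, it has none of the three properties in Conjecture~\ref{conj}. Together with Theorem~\ref{thmC}(2), this proves the conjecture for every closed subvariety $X$.

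Now let $Y$ be the Zariski closure of an entire curve in $X$. If $Y$ is fiberwise hyperbolic, then it is a translate of an abelian subvariety by Theorem~\ref{thm:dense}. Otherwise Lemma~\ref{lem:fail} applies to $Y$. In both cases $Y=\Exc'(Y)\subseteq\Exc'(X)$. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{corD}]
A closed embedding $X\subseteq\mG_a^N$ together with $p$ realizes $X$ as a closed subvariety of $\mG_a^N\times A$ with $\rd(X)\leq1$. So Theorem~\ref{thmC}(2) applies. Under the additional hypothesis, every closed subvariety of $X$ is fiberwise hyperbolic. None of them is complete, since $X$ is affine. By Theorem~\ref{thm:dense}, $X$ contains no entire curve.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corE}]
For semi-abelian $G$, this property is Noguchi's logarithmic Bloch--Ochiai theorem \cite{Nog}. Suppose that $H=\mG_a$, and let $Y$ be the Zariski closure of an entire curve. If $\rd(Y)=0$, apply Theorem~\ref{thm:dense}. If $\rd(Y)=1$, then $Y=\pi^{-1}(\overline{\pi(Y)})$, which is a translate of a subgroup by the Bloch--Ochiai theorem. Every other $G$ contains $\mG_a^2$ or $\mG_a\times\mG_m$. The curves $z\mapsto(z,z^2)$ and $z\mapsto(e^z,e^z)$ in these groups have Zariski closures that are not translates of subgroups.
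\end{proof}

\end{document}
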